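\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{defi}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\p}{\mathbb{P}}
\newcommand{\ol}{\mathcal{O}}
\newcommand{\ma}{\mathcal}
\newcommand{\wt}{\widetilde}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\NEb}{\overline{\operatorname{NE}}}
\newcommand{\Chow}{\operatorname{Chow}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\IC}{\mathit{IC}}
\newcommand{\IH}{\mathit{IH}}
\newcommand{\step}[1]{\medskip\noindent\emph{#1}\par\nopagebreak}

\begin{document}
\title{On unsplit families of rational curves of large degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
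\subjclass[2020]{14E30, 14J45, 14M22}

\begin{abstract}
Let $V$ be a covering and unsplit family of rational curves of anticanonical degree $d$ on a smooth complex projective variety of dimension $n$. We prove that if $n\leq 2d$, then $V$ generates an extremal ray of the Mori cone, and the fibers of its contraction are the $V$-equivalence classes. If $n<2d$, this contraction is equidimensional. Both bounds are optimal for every $d$.
\end{abstract}
\maketitle

\section{Introduction}

\noindent Let $X$ be a smooth complex projective variety of dimension $n$. By a \emph{covering and unsplit family of rational curves} on $X$ we mean an irreducible component $V$ of the space $\operatorname{RatCurves}^{\rm n}(X)$ of \cite[II.2]{kollar} such that:
\begin{enumerate}[$\circ$]
\item the curves of $V$ cover $X$;
\item $V$ is proper, so that these curves never degenerate to reducible or multiple cycles.
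\end{enumerate}
We write $[V]$ for the numerical class of the curves of $V$, and
$$d:=-K_X\cdot[V]\geq 2$$
for their \emph{degree}. Two points are \emph{$V$-equivalent} if a chain of curves of $V$ joins them, and $f_V$ denotes the dimension of a general equivalence class. A \emph{geometric quotient} for $V$ is a morphism from $X$ onto a normal projective variety whose fibers are exactly the equivalence classes.

Bonavero, Casagrande and Druel \cite{BCD} studied the following problem, more generally for quasi-unsplit families on singular varieties.

\medskip

\noindent{\bf Question.} When is $\R_{\geq 0}[V]$ an extremal ray of $\NEb(X)$, and when does $V$ have a geometric quotient?

\medskip

They proved that both properties hold if $f_V\geq n-3$, and that the quotient is equidimensional if $f_V\geq n-2$ \cite[Theorems 1 and 2]{BCD}. In general one only knows that $f_V\geq d-1$, so in terms of the degree their theorems cover the ranges $n\leq d+2$ and $n\leq d+1$.

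Better bounds are known when the curves of $V$ have degree one for some ample line bundle. Extremality was then proved by Beltrametti, Sommese and Wi\'sniewski for $n\leq 2d-2$ \cite{BSW}, and by Novelli and Occhetta for $n\leq 2d-1$ \cite{NO1} and later for $n\leq 2d+1$ \cite{NO2}. These proofs use the line bundle to force other extremal rays to have large length.

We determine the exact range for arbitrary unsplit families.

\begin{thm}\label{main}
Let $X$ be a smooth complex projective variety of dimension $n$, and let $V$ be a covering and unsplit family of rational curves of degree $d$ on $X$.

If $n\leq 2d$, then $\R_{\geq 0}[V]$ is an extremal ray of $\NEb(X)$, and its Mori contraction is the geometric quotient for $V$. If $n\leq 2d-1$, this contraction is equidimensional.
\end{thm}

For $d=2$ these are the bounds $n\leq 4$ and $n\leq 3$ of \cite{BCD}. In the special case where the general fiber is $\p^{d-1}$, the last assertion is the equidimensionality predicted by the scroll conjecture of Beltrametti and Sommese \cite[Conjecture 14.1.10]{BS}; see \cite{HN} for earlier work on it.

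\begin{thm}\label{sharp}
For every $d\geq 2$ there are pairs $(X,V)$ as above such that:
\begin{enumerate}[$(i)$]
\item $n=2d$ and the geometric quotient is not equidimensional;
\item $n=2d+1$ and $\R_{\geq 0}[V]$ is not an extremal ray of $\NEb(X)$.
\end{enumerate}
\end{thm}

Taking products, we see that the numbers $n$ and $d$ guarantee extremality if and only if $n\leq 2d$. In particular the theorem of \cite{NO2} does not extend to all unsplit families.

Theorem \ref{main} follows from a bound which holds in every dimension. Let $B\subset X$ be the \emph{base locus} of $V$, that is, the union of the equivalence classes of dimension greater than $f_V$.

\begin{thm}\label{base}
Let $V$ be a covering and unsplit family of rational curves of degree $d$ on a smooth complex projective variety of dimension $n$. Let $G\subseteq B$ be a nonempty closed subvariety, no curve of which lies in a $V$-equivalence class. Then $\dim G\leq n-2d$.
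\end{thm}

It gives a larger range when $X$ has more positivity.

\begin{cor}\label{fano}
Let $X$ and $V$ be as in Theorem \ref{base}. Then $\R_{\geq 0}[V]$ is an extremal ray of $\NEb(X)$ in each of the following cases:
\begin{enumerate}[$(i)$]
\item $X$ is a Fano manifold of pseudoindex $\iota$, and $n\leq 2d+\iota$;
\item there is an ample line bundle $H$ with $H\cdot[V]=1$ and $K_X+dH$ nef, and $n\leq 3d$.
\end{enumerate}
\end{cor}

In case $(ii)$, the bound given by \cite[Proposition 4.1]{NO2} is $n\leq d+f_V+3$.

The proof of Theorem \ref{base} has two parts. In Section \ref{sec:contr} we construct an analytic quotient near a suitable class in $B$, without assuming extremality. There we filter by multiplier ideals, an idea taken from the Koll\'ar--Shokurov connectedness theorem and from \cite{HM}. In Section \ref{sec:cohom} we show that the fiber dimension of such a quotient cannot jump at an isolated point if the total space has dimension less than $2d$. This rests on a theorem of Barth type, obtained by applying the relative hard Lefschetz theorem to spaces of chains of curves. The use of hard Lefschetz to prove Barth's theorem goes back to Hartshorne \cite{hartshorne}.

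\section{Set-up on unsplit families}

\noindent We fix $X$ and $V$ as in the introduction, write $f:=f_V$, and say ``class'' for ``$V$-equivalence class'' when speaking of subsets of $X$. A subset of a variety mapping to $X$ is \emph{$V$-connected} if its image lies in one class.

The universal family $\ma{C}\to V$ is a $\p^1$-bundle, and $\dim V=n+d-3$. Let $\Gamma\subset X\times X$ be the image of $\ma{C}\times_V\ma{C}$. It is irreducible and contains the diagonal. By bend-and-break, only finitely many curves of $V$ pass through two distinct points, so
$$\dim\Gamma=n+d-1\qquad\text{and}\qquad f\geq d-1.$$

We recall some facts from \cite[Lemma 1, Remark 1 and Proposition 1]{BCD}. Every curve contained in a class is numerically proportional to $[V]$. There are normal projective varieties $Y$, $Z$ and morphisms
$$Y\xleftarrow{\ p\ }Z\xrightarrow{\ e\ }X,$$
where $Z$ is the normalization of the family of limits of general classes, with the following properties.
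\begin{enumerate}[(a)]
\item The map $Z\to Y\times X$ is finite, $e$ is birational, and the fibers of $p$ are connected, $V$-connected and of dimension $f$.
\item $B$ is the image of the exceptional locus of $e$. In particular it is closed, of codimension at least $2$.
\item The fibers of $q:=p\circ e^{-1}\colon X\setminus B\to Y$ are classes.
\end{enumerate}

\begin{lemma}\label{divisor}
There are a divisor $D$ on $X$ with $D\cdot[V]=0$, an ample Cartier divisor $\lambda$ on $Y$ and an effective Cartier divisor $E_Y$ on $Y$, such that
$$e^*D=p^*(\lambda+E_Y)$$
and $E_Z:=p^*E_Y$ has support $e^{-1}(B)$. An irreducible curve $C\not\subset B$ satisfies $D\cdot C\geq 0$, with equality only if $C$ lies in a class.
\end{lemma}

\begin{proof}
Take $\lambda$ ample and set $D:=e_*p^*\lambda$. A general curve of $V$ misses $B$ and is contracted by $q$, so $D\cdot[V]=0$. The divisor $E_Z:=e^*D-p^*\lambda$ is $e$-exceptional and $-E_Z$ is $e$-ample. By the negativity lemma it is effective, with support $e^{-1}(B)$.

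Now $E_Z$ does not dominate $Y$, and it is numerically trivial on the fibers of $p$. Since $p$ is equidimensional, Zariski's lemma gives $E_Z=p^*E_Y$ for an effective $\Q$-divisor $E_Y$. Locally on $Y$ the map $p$ has a finite multisection, and the norm of an equation of $E_Z$ on it defines a multiple of $E_Y$. So $E_Y$ is Cartier after replacing $\lambda$ by a multiple. The last assertion follows by computing $D\cdot C$ on the strict transform of $C$.
\end{proof}

For $W\subseteq X\times X$ we regard $W\times_X\Gamma$ as the set of triples $(x,z,y)$ with $(x,z)\in W$ and $(z,y)\in\Gamma$. We map it to $X\times X$ by $(x,y)$.

\begin{lemma}\label{generic}
There are irreducible subvarieties $\Gamma=W_1\subset\cdots\subset W_l$ of $X\times X$ such that each $W_{i+1}$ is the image of an irreducible component $S_i$ of $W_i\times_X\Gamma$, and $W_l\supseteq P\times P$ for every fiber $P$ of $q$.
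\end{lemma}

\begin{proof}
If the image of some component of $W_i\times_X\Gamma$ strictly contains $W_i$, call it $W_{i+1}$. Let $W$ be the variety at which this process stops. Take a component of $W\times_X\ma{C}$ dominating $W$, and let $y$ run along the chosen curve through $z$. This gives an irreducible subset of $W\times_X\Gamma$ whose image contains $W$, hence equals $W$. So if $(x,z)\in W$ is general and $y$ lies on a curve of $V$ through $z$, then $(x,y)\in W$.

The fibers $W^z:=\{x\mid (x,z)\in W\}$ therefore define a rational map $X\dashrightarrow\Chow(X)$ which is constant on a general curve of $V$. Such a curve is free and avoids the indeterminacy locus \cite[II.3.7]{kollar}. Hence the members of the linear system defining this map have degree zero on $V$, and are unions of classes. Thus the map is constant on a general class $P$. As $z\in W^z$, we get $P\times P\subseteq W$. The other fibers of $q$ are limits of general ones.
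\end{proof}

We will also use the following form of Campana's theorem.

\begin{lemma}\label{quot}
Let $M$ be a smooth projective variety with a morphism to $X$. There is an almost holomorphic map from $M$ to an irreducible projective variety $T\subset\Chow(M)$, whose general fibers are the corresponding cycles $M_\tau$, such that:
\begin{enumerate}[$\circ$]
\item $M_\tau$ is connected and $V$-connected for every $\tau\in T$;
\item for very general $\tau$, every irreducible $V$-connected subvariety of $M$ which meets $M_\tau$ is contained in $M_\tau$.
\end{enumerate}
\end{lemma}

\begin{proof}
The pairs of points joined by a chain of $l$ curves of $V$ form a closed subset $R_l$ of $X\times X$. The connected cycles $G$ on $M$ such that $G\times G$ maps into some $R_l$ form countably many proper families. By Baire's theorem they include all irreducible $V$-connected subvarieties. Any finite set of these families has an almost holomorphic quotient (\cite{campana}, \cite[IV.4.16]{kollar}). Choose the set so that the quotient has the smallest dimension, and let $T$ be the closure in $\Chow(M)$ of its general fibers. Adding one more family does not change the general fiber, which gives the second property. For a suitable $l$, the set $M_\tau\times M_\tau$ maps into $R_l$ for general $\tau$, hence for all $\tau$.
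\end{proof}

We call all the cycles $M_\tau$ the \emph{fibers} of $M$.

\section{A local quotient along the base locus}\label{sec:contr}

\noindent A class contained in $B$ is a priori only a countable union of closed subsets. We show that a suitable one is closed, and that a quotient exists around it.

\begin{prop}\label{local}
Assume that $B\neq\emptyset$. There is an integer $t\geq 0$ with the following properties.
\begin{enumerate}[$(i)$]
\item A subvariety of $B$ containing no $V$-connected curve has dimension at most $t$.
\item There are an open subset $U\subseteq X$ for the classical topology, a proper morphism $g\colon U\to\Omega$ onto a Stein space whose fibers are classes, and a holomorphic map $u\colon\Omega\to\C^t$. The restriction of $u$ to $g(B\cap U)$ has finite fibers, and its image has nonempty interior.
\end{enumerate}
\end{prop}

We use Fujiki's contraction theorem \cite[Theorem 2]{fujiki}. \emph{Let $A$ be an effective Cartier divisor on a complex space $M$, and let $u\colon A\to\Delta$ be proper and surjective. If $\ol_A(-A)$ is $u$-ample and $R^1u_*\ol_A(-jA)=0$ for all $j>0$, then $u$ extends to a proper morphism from $M$ onto a complex space containing $\Delta$ as a closed subspace, which maps $M\setminus A$ isomorphically onto the complement of $\Delta$.}

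\begin{proof}
Let $\nu\colon\wt Z\to X$ be a sequence of blow-ups with smooth centers over $B$, which factors through $Z$ and such that $\nu^{-1}(B)=\bigcup E_i$ has simple normal crossings. Let $E=\sum m_iE_i$ be the pull-back of $E_Z$; all $m_i$ are positive. Let $\pi_i\colon E_i\dashrightarrow T_i$ be given by Lemma \ref{quot}, and set
$$t:=\max_i\dim T_i.$$
A subvariety $G$ as in $(i)$ is the image of a subvariety of the universal cycle over some $T_i$. The fibers of that subvariety over $T_i$ have finite images in $G$, so $\dim G\leq t$. It remains to prove $(ii)$.

\step{Step 1: a filtration of $\ol_X$.}
Let $A$ be an ample $\Q$-divisor on $X$ with $A\cdot[V]=d$. Choose rational numbers $0<\varepsilon_i<1$ such that $\nu^*A-\sum\varepsilon_iE_i$ is ample. For $s\geq 0$ put $\Delta_s:=sE+\sum\varepsilon_iE_i$. After perturbing the $\varepsilon_i$, each $\Delta_s$ has at most one integral coefficient. As $s$ grows, $\lfloor\Delta_s\rfloor-K_{\wt Z/X}$ then runs through a sequence of divisors
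$$M_0=-K_{\wt Z/X},\qquad M_{l+1}=M_l+E_{i(l)}.$$
Set $\ma{I}_l:=\nu_*\ol_{\wt Z}(-M_l)$ and $\ma{G}_l:=\ol_{E_{i(l)}}(-M_l)$. The $\ma{I}_l$ are decreasing ideals, $\ma{I}_0=\ol_X$, and $\ma{I}_l$ has zero set $B$ for large $l$. Since $-\Delta_s$ is $\nu$-ample, the relative Kawamata--Viehweg vanishing theorem \cite[Theorem 1-2-3]{KMM} gives $R^1\nu_*\ol_{\wt Z}(-M_l)=0$ for all $l$. Hence
\begin{equation}\label{graded}
\ma{I}_l/\ma{I}_{l+1}=\nu_*\ma{G}_l.
\end{equation}
Let $i=i(l)$, and let $s$ be the value at which $M_l$ changes to $M_{l+1}$. Then
$$\ma{G}_l\equiv K_{E_i}+\{\Delta_s\}|_{E_i}+(-\nu^*K_X-\Delta_s)|_{E_i}.$$
On a fiber of $E_i$ we have $-\nu^*K_X\equiv\nu^*A$, and $-E$ is nef by Lemma \ref{divisor}. So the last term is ample on the fibers. Over the open subset of $T_i$ where $\pi_i$ is a proper morphism, the same vanishing theorem gives
\begin{equation}\label{vanish}
R^1\pi_{i*}\ma{G}_l=0.
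\end{equation}

\step{Step 2: choice of the class.}
For $i\neq j$, let $T_{ij}\subseteq T_i\times T_j$ be the closed set of pairs of fibers which meet. Call a point $\tau\in T_i$, or its fiber, \emph{good} if:
\begin{enumerate}[$\circ$]
\item $\dim T_i=t$, and $T_i$ is smooth at $\tau$;
\item $\pi_i$ is a smooth proper morphism over a neighborhood of $\tau$, and the second property of Lemma \ref{quot} holds for $\tau$;
\item every component of any $T_{ij}$ whose image in $T_i$ contains $\tau$ dominates $T_i$.
\end{enumerate}
The other points lie in countably many varieties of dimension less than $t$.

Say $\dim T_1=t$, and let $F\subseteq B$ be the class containing the image of a very general fiber of $E_1$. We claim that all fibers contained in $\nu^{-1}(F)$ are good. Indeed, the pairs of fibers mapping to the same class form a countable union of closed subsets of $T_1\times T_j$. If the claim failed, there would be an irreducible closed set of such pairs which dominates $T_1$ and whose image in $T_j$ has dimension less than $t$. Every point of $T_1$ would then lie on a curve of fibers mapping to a single class. This contradicts Lemma \ref{quot}.

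Let $\ma{F}$ be the set of fibers, of all the $E_i$, contained in $\nu^{-1}(F)$. They cover $\nu^{-1}(F)$, and every irreducible subvariety of $E_j\cap\nu^{-1}(F)$ lies in a unique fiber of $E_j$. Applying this to the components of $E_j\cap\nu^{-1}(\nu(G))$, we see that for $G\in\ma{F}$ the set $\nu(G)$ meets $\nu(G')$ for only finitely many $G'\in\ma{F}$. It also follows that each curve of $V$ in $F$ lies in some $\nu(G)$.

\step{Step 3: the set $\ma{F}$ is finite.}
Let $L$ be the set $F$, with the topology in which a subset is closed if its intersection with each $\nu(G)$ is closed for the classical topology. By Step 2, $L$ is connected and locally compact, and the $\nu(G)$ form a locally finite covering by compact sets. We restrict analytic sheaves from $X$ to $L$, and from $\wt Z$ to $G$, as sheaves of abelian groups, so that stalks are unchanged.

By \eqref{graded} and proper base change, $(\ma{I}_l/\ma{I}_{l+1})|_L$ is the direct sum of the sheaves $\nu_*(\ma{G}_l|_G)$, where $G\in\ma{F}$ runs through the fibers of $E_{i(l)}$. The group $H^1$ of such a summand injects into $H^1(G,\ma{G}_l|_G)$, which is a stalk of \eqref{vanish}. Hence $H^1_c(L,\ma{I}_l/\ma{I}_{l+1})=0$, and
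\begin{equation}\label{lift}
H^0_c(L,\ol_X/\ma{I}_{l+1})\longrightarrow H^0_c(L,\ol_X/\ma{I}_l)\quad\text{is surjective for all }l.
\end{equation}

Let $l_0$ be the first index such that the zero set of $\ma{I}_{l_0}$ meets $F$, and let $i=i(l_0-1)$. Over the Zariski open neighborhood of $F$ where $\ma{I}_{l_0-1}=\ol_X$, the only positive coefficient of $M_{l_0}$ is that of $E_i$, and it equals $1$. On this neighborhood $\ma{I}_{l_0}$ is the ideal of $\Sigma:=\nu(E_i)$, and \eqref{graded} gives
$$\ol_\Sigma\subseteq\nu_*\ol_{E_i}\subseteq\nu_*\ma{G}_{l_0-1}=\ol_\Sigma.$$
Fix a fiber $G_0\in\ma{F}$ of $E_i$, over $\tau_0\in T_i$. A holomorphic germ on $(T_i,\tau_0)$ thus defines a section of $\ol_X/\ma{I}_{l_0}$ on $L$, supported on $\nu(G_0)$.

Apply this to the germ $1$, and lift it by \eqref{lift} to a compactly supported section of $\ol_X/\ma{I}_l$, where $\ma{I}_l$ has zero set $B$. The values of this section define a holomorphic, hence constant, function on each $G\in\ma{F}$. Since $L$ is connected, the value is $1$ everywhere. So $L$ is compact. It follows that $\ma{F}$ is finite, that $F$ is Zariski closed, and that $L=F$ as topological spaces.

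\step{Step 4: functions on $B$ which cut out $F$.}
Apply the same construction to local coordinates on $(T_i,\tau_0)$. We obtain compatible $t$-tuples $u$ of sections of $\ol_X/\ma{I}_l$, for all $l\geq l_0$, each defined near $F$. They vanish at the points of $F$, since $F$ is compact and connected.

Let $G\in\ma{F}$ lie over $\tau\in T_j$. Then $u$ is constant on the nearby fibers of $E_j$, and defines a germ $u_G\colon(T_j,\tau)\to(\C^t,0)$. We claim that all the germs $u_G$ are finite. This holds for $u_{G_0}$, which is an isomorphism. As $\nu^{-1}(F)$ is connected, it suffices to pass from $G$ to another fiber $G'\in\ma{F}$, over $\tau'\in T_{j'}$, which meets $G$. The germ of $T_{jj'}$ at $(\tau,\tau')$ is finite over both factors, because $\ma{F}$ is finite. It surjects onto both, because $\tau$ and $\tau'$ are good. The maps $u_G$ and $u_{G'}$ agree on it, so one is finite if the other is.

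Thus, near $F$, the map $u\colon B\to\C^t$ has fiber $F$ over $0$, its fibers are finite unions of images of fibers of the $E_j$, and its image is a neighborhood of $0$.

\step{Step 5: the contraction.}
Set $F_Y:=p(e^{-1}(F))$; since $F$ is a class, $p^{-1}(F_Y)=e^{-1}(F)$. Given $N$, we have $\ma{I}_l\ol_Z\subseteq\ol_Z(-NE_Z)$ for large $l$. So $u$ defines compatible sections of the sheaves $p_*\ol_{NE_Z}$ near $F_Y$. With $\ma{R}:=R^1p_*\ol_Z$, there are exact sequences
$$0\to\ol_{NE_Y}\to p_*\ol_{NE_Z}\to\ma{K}_N\to 0,\qquad \ma{K}_N:=\ker\bigl(\ma{R}(-NE_Y)\to\ma{R}\bigr).$$
The sections of $\ma{R}$ supported on $E_Y$ are killed by $\ol_Y(-N_0E_Y)$ for some $N_0$, so the maps $\ma{K}_{N+N_0}\to\ma{K}_N$ are zero. Therefore $u$ descends to every $NE_Y$, near $F_Y$.

Replace $Y$ by a small neighborhood of $F_Y$. By Step 4 we may assume that $u\colon E_Y\to\Delta$ is proper and surjective onto a ball $\Delta\subset\C^t$, with central fiber $F_Y$. On $F_Y$ we have $-E_Y\equiv\lambda$ by Lemma \ref{divisor}. After shrinking, $-E_Y$ is then $u$-ample, and there is $N$ such that $R^1u_*\ol_{E_Y}(-jE_Y)=0$ for all $j\geq N$. These sheaves filter the positive powers of $\ol_{NE_Y}(-NE_Y)$. After shrinking again, Fujiki's theorem applies to $u\colon NE_Y\to\Delta$. It gives a morphism $\mu$ from a neighborhood of $F_Y$ onto a complex space $\Omega\supseteq\Delta$.

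Near $F$, the map $\mu\circ p$ is constant on the fibers of $e$. So it descends to a morphism $g$ on a neighborhood of $F$ in $X$, with $g^{-1}(0)=F$. We may assume that $g$ is proper, that $\Omega$ is Stein, and that the coordinates of $\Delta$ extend to a map $u\colon\Omega\to\C^t$.

Since $V$ is proper and $F$ is a class, the curves of $V$ passing close enough to $F$ stay in the domain of $g$. They are contracted because $\Omega$ is Stein. After a last shrinking, the fibers of $g$ are therefore unions of classes. Their connected components are $V$-connected, by (c) outside $B$ and by Step 4 in $B$. The Stein factorization of $g$ has the required properties.
\end{proof}

\section{Cohomology of a special class}\label{sec:cohom}

\noindent We keep the notation of Proposition \ref{local}. The aim of this section is the following inequality.

\begin{prop}\label{ineq}
We have $n-t\geq 2d$.
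\end{prop}

Choose a general fiber of $u\circ g$ meeting $B$. It is smooth of dimension $n-t$, none of its components lies in $B$, and it meets $B$ in finitely many classes. From now on $F$ denotes one of these classes, and $X'$ is the germ of the fiber along $F$. By Stein factorization we get a projective morphism $g\colon X'\to(\Omega',0)$ onto a normal germ. Its central fiber is $F$, and its other fibers are fibers of $q$. Let $P$ be a general fiber, and set
$$n':=n-t,\qquad k:=\dim F>f,\qquad c:=n'-k>0,\qquad m:=n'-f=\dim\Omega'.$$

All spaces in this section are projective over $\Omega'$ and are taken as germs along their central fiber. The central fiber of $M$ is written $M_0$. Cohomology has rational coefficients. Thus $H^*(M)=H^*(M_0)$, and we write $H^*_0(M)$ for cohomology with supports in $M_0$. In particular $H^j(X')=0$ for $j>2k$, the group $H^j_0(X')$ is dual to $H^{2n'-j}(X')$, and $H^j_0(X')=0$ for $j<2c$. Let $h\in H^2(X')$ be the class of an ample divisor of $X$.

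For $M$ irreducible, $\IC_M$ is the intersection complex, shifted so that it equals $\Q$ on the smooth locus. It comes with a \emph{unit} $\Q_M\to\IC_M$. Its cohomology groups, without and with supports, are $\IH^*(M)$ and $\IH^*_0(M)$.

We use the decomposition and relative hard Lefschetz theorems in the following form (\cite{BBD,deligne}, and \cite[Th\'eor\`eme 5.3.1]{saito} in the analytic setting). \emph{Let $\varphi\colon S\to W$ be projective, with $S$ irreducible of dimension $s$, and let $\eta$ be a $\varphi$-ample class. There are perverse sheaves $\ma{P}_r$ on $W$, each a direct sum of intersection complexes of local systems on irreducible subvarieties, and an isomorphism}
\begin{equation}\label{DT}
\bigoplus_{r\geq 0}\ \bigoplus_{a=0}^{r}\ \ma{P}_r[r-2a-s]\ \xrightarrow{\ \sim\ }\ R\varphi_*\IC_S
\end{equation}
\emph{whose restriction to the summand $(r,a)$ is obtained by applying $\eta^a$ to its restriction to the summand $(r,0)$.}

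\begin{lemma}\label{theta}
Assume moreover that $\varphi$ is surjective. There are morphisms
$$\IC_W\longrightarrow R\varphi_*\IC_S\xrightarrow{\ \theta\ }\IC_W,$$
compatible with the units, such that $\theta(\eta\beta)=0$ in each of the following cases:
\begin{enumerate}[$\circ$]
\item $\beta\in\IH^j(S)$ and $j<s-\dim W$;
\item $\beta\in\IH^j_0(S)$ and $j<s-\dim W_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
On a dense open subset of $W$, the summand $(s-\dim W,0)$ of \eqref{DT} is the permutation local system $R^0\varphi_*\IC_S$. The unit spans a constant direct summand of it. So $\IC_W$ is a direct summand of the summand $(s-\dim W,0)$, and we take the inclusion and the projection. Compatibility with the units is an equality in $\IH^0(S)=\Q$ or in $\IH^0(W)=\Q$, and can be checked on the open subset.

The cohomology of a perverse sheaf on $W$ vanishes in degrees less than $-\dim W$. With supports in $W_0$ it vanishes in degrees less than $-\dim W_0$, because exceptional restriction to $W_0$ is left exact for the perverse $t$-structure. In both cases, then, $\beta$ has no component in the summands $(r,r)$. Hence $\eta\beta$ lies in the summands $(r,a)$ with $a\geq 1$, on which $\theta$ vanishes.
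\end{proof}

The maps induced on cohomology are $H^*(W)$-linear, since they come from morphisms of complexes on $W$. Below, a subscript $x$, $y$ or $z$ denotes pull-back by the corresponding projection to $X'$.

\begin{defi}
Let $W\subseteq X'\times_{\Omega'}X'$ be irreducible. An element $\alpha$ of $H^j(X')$ (respectively, of $H^j_0(X')$) is \emph{divisible on $W$} if there is a connected manifold $M$, mapping onto $W$, such that
$$\alpha_x-\alpha_y=(h_x-h_y)\beta$$
for some $\beta$ in $H^{j-2}(M)$ (respectively, in $H^{j-2}_0(M)$).
\end{defi}

This property passes to irreducible subvarieties of $W$. By Lemma \ref{theta}, it is equivalent to the same relation in the intersection cohomology of $W$, and then it holds on every such $M$. The two versions, without and with supports, are kept distinct.

Set $\Gamma':=\Gamma\cap(X'\times X')$. Since $g$ contracts the curves of $V$, it is cut out in $\Gamma$ by $t$ equations. So its components have dimension at least $n'+d-1$.

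\begin{lemma}\label{compose}
Let $\alpha$ belong to $H^j(X')$ (respectively, to $H^j_0(X')$).
\begin{enumerate}[$(i)$]
\item $\alpha$ is divisible on every component of $\Gamma'$.
\item Let $S$ be an irreducible variety of triples $(x,z,y)$ in $X'\times_{\Omega'}X'\times_{\Omega'}X'$, and let $W$ be its image by $(x,y)$. Assume that $\alpha$ is divisible on its images by $(x,z)$ and by $(z,y)$. Then $\alpha$ is divisible on $W$, provided that
$$j\leq\dim S-\dim W+1\qquad(\text{respectively, }\ j\leq\dim S-2k+1).$$
\end{enumerate}
\end{lemma}

\begin{proof}
$(i)$ Let $\ma{C}'\to V'$ be the family of curves of $V$ contained in $X'$. By the Leray--Hirsch theorem, the pull-back of $\alpha$ to $\ma{C}'$ is $\alpha''+h\alpha'$, with $\alpha'$ and $\alpha''$ coming from $V'$. The same holds with supports. On $\ma{C}'\times_{V'}\ma{C}'$ we get $\alpha_x-\alpha_y=(h_x-h_y)\alpha'$.

$(ii)$ Adding the two given relations on a manifold over $S$, and projecting to intersection cohomology, we find
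$$\alpha_x-\alpha_y=(h_x-h_y)\beta_1+(h_z-h_y)\beta_2$$
in $\IH^j(S)$ (respectively, in $\IH^j_0(S)$). The class $\eta:=h_z-h_y$ is relatively ample for $S\to W$, and $\dim W_0\leq 2k$. Apply the map $\theta$ of Lemma \ref{theta}. It kills the last term, and gives $\alpha_x-\alpha_y=(h_x-h_y)\theta(\beta_1)$.
\end{proof}

We deduce the theorem of Barth type announced in the introduction. Set $\delta:=\max(f,k-c)$, so that $\dim X'\times_{\Omega'}X'=n'+\delta$.

\begin{lemma}\label{barth}
Let $\alpha\in H^{2i}(X')$, with $2i\leq 2d-1-\delta$. If $\alpha$ vanishes on $P$, then it vanishes on a resolution of each irreducible component of $F$.
\end{lemma}

\begin{proof}
Let $\Gamma'_l$ be the space of chains $(x_0,\dotsc,x_l)$ with all $(x_{a-1},x_a)\in\Gamma'$. As $X'$ is smooth, each of its components $S$ has dimension at least $n'+l(d-1)$. We show by induction on $l$ that $\alpha$ is divisible on the image $W$ of $S$ by $(x_0,x_l)$. The case $l=1$ is Lemma \ref{compose}$(i)$.

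Let $l\geq 2$. For $0<a<l$, let $S^a$ be the image of $S$ by $(x_0,x_a,x_l)$. A fiber of $S\to W$ embeds in the product of the corresponding fibers of the maps $S^a\to W$. Since $\delta\geq d-1$, this gives
$$\sum_{a=1}^{l-1}(\dim S^a-\dim W)\ \geq\ l(d-1)-\delta\ \geq\ (l-1)(2d-2-\delta).$$
So $2i\leq\dim S^a-\dim W+1$ for some $a$. The images of $S^a$ by $(x_0,x_a)$ and by $(x_a,x_l)$ lie in images of shorter chain spaces, so $\alpha$ is divisible on them. Lemma \ref{compose}$(ii)$ completes the induction.

Let $F_1$ be a component of $F$ of dimension $k$, let $F_b$ be any component, and let $\wt F_1$, $\wt F_b$ be resolutions. Since $F$ is a class, Baire's theorem shows that $F_b\times F_1$ lies in one of the varieties $W$ above. Hence $\alpha\otimes 1-1\otimes\alpha$ is a multiple of $h\otimes 1-1\otimes h$ in $H^*(\wt F_b)\otimes H^*(\wt F_1)$.

Note that $i\leq d/2\leq f$. On the part of degree $2i$ of this tensor product, consider the map
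$$\omega\otimes\omega'\longmapsto\frac{\int_{\wt F_1}\omega'h^{k-j}}{\int_{\wt F_1}h^k}\ \omega h^j\qquad(\deg\omega'=2j),$$
extended by zero when $\omega'$ has odd degree. It kills the multiples of $h\otimes 1-1\otimes h$. Therefore $\alpha=\mu h^i$ on $\wt F_b$, where $\mu\in\Q$ does not depend on $b$. Finally, $P$ is homologous to an effective cycle on $F$, so $0=\int_P\alpha h^{f-i}=\mu\int_Ph^f$, and $\mu=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{ineq}]
Suppose that $n'\leq 2d-1$. Then
\begin{equation}\label{numbers}
c<m\leq 2d-1-f\leq f+1.
\end{equation}
Let $F_1$ be a component of $F$ of dimension $k$, and let $\alpha\in H^{2c}_0(X')$ be its fundamental class. It is nonzero, because $\int_{F_1}h^k>0$.

Apply \eqref{DT} to $g$, with $\eta=h$ and $s=n'$. Consider a direct summand of $\ma{P}_r$ with irreducible support of dimension $\sigma\leq m$. Through the summand $(r,r)$, it contributes in degree $n'+r-\sigma$ to the cohomology of the fiber over a general point of its support. It follows that
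\begin{equation}\label{range}
r\leq f\ \text{ if }\sigma>0,\qquad r\leq 2k-n'=k-c\ \text{ if }\sigma=0.
\end{equation}

\step{First case: $2c\leq m$.}
We first show that $h^{k-c}\alpha\neq 0$ in $H^{2k}(X')$. This is the nondegeneracy of an intersection form of the kind studied in \cite{dCM}. The costalk at $0$ of a perverse intersection complex with $\sigma>0$ lies in positive degrees. By \eqref{range}, such summands contribute to $H^j_0(X')$ only for $j\geq n'-f+1=m+1$. So $\alpha$ comes from summands supported at $0$, with $n'-r+2a=2c$. Again by \eqref{range}, this forces $(r,a)=(k-c,0)$. Then $h^{k-c}\alpha$ is a nonzero element of the part of the summand $(k-c,k-c)$ supported at $0$, and it remains nonzero when supports are forgotten.

On the other hand $\delta=k-c$ in this case, so $2c=n'-\delta\leq 2d-1-\delta$. The image of $\alpha$ in $H^{2c}(X')$ vanishes on $P$. By Lemma \ref{barth}, $h^{k-c}\alpha$ has degree zero on every $k$-dimensional component of $F$. So it is zero in $H^{2k}(X')=H^{2k}(F)$, a contradiction.

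\step{Second case: $2c>m$.}
Now $\delta=f$, and $2(k-f)=2(m-c)<m\leq 2d-1-\delta$.

Let $W\subseteq X'\times_{\Omega'}X'$ be the closure of the union of the general products $P\times P$. We claim that $\alpha$ is divisible on $W$, with supports. Take $W_i$ and $S_i$ from Lemma \ref{generic}. Since $X$ is smooth, $\dim S_i\geq\dim W_i+d-1\geq n+2d-2$. Every component of $W_{i+1}\cap(X')^2$ is the image of a component $S$ of $S_i\cap(X')^3$, and the latter is cut out in $S_i$ by $t$ equations. Thus
$$\dim S-2k+1\ \geq\ n'+2d-1-2k\ \geq\ 2c.$$
By Lemma \ref{compose} and induction on $i$, the element $\alpha$ is divisible on all components of $W_i\cap(X')^2$. For the last index this set contains $W$, which proves the claim.

So on a resolution $\wt W$ of $W$ we have $\alpha_x-\alpha_y=(h_x-h_y)\beta$ in $H^{2c}_0(\wt W)$. Since $h^{k+1}=0$, we obtain
\begin{equation}\label{telescope}
(\alpha_x-\alpha_y)\sum_{i=0}^kh_x^ih_y^{k-i}=0.
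\end{equation}

Let $\omega\in H^{2f+2i}(X')$, and consider the elements $x_*(\omega_y)$ and $y_*(\omega_x)$ of $H^{2i}(X')$. For $i=0$ they equal the constant $\int_P\omega$. For $i<0$ and for $i>k-f$ they are zero. For $0<i\leq k-f$ they vanish on $P$, because $\omega$ vanishes near $P$; by Lemma \ref{barth} they then vanish on a resolution of $F_1$.

Now multiply \eqref{telescope} by $\gamma_x$, where $\gamma\in H^{2f}(X')$, and integrate over $\wt W$. By the projection formula and the previous paragraph,
\begin{align*}
0&=\sum_{i=0}^k\int_{F_1}\gamma h^i\,x_*(h_y^{k-i})-\sum_{i=0}^k\int_{F_1}h^{k-i}\,y_*(\gamma_xh_x^i)\\
&=\int_Ph^f\cdot\int_{F_1}\gamma h^{k-f}-\int_{F_1}h^k\cdot\int_P\gamma.
\end{align*}
As $\gamma$ is arbitrary, $h^{k-f}\alpha$ is a nonzero multiple of $[P]\neq 0$ in $H^{2m}_0(X')$.

We show that this is impossible by locating both sides in \eqref{DT}. By \eqref{range} we have $r\leq f$ for all summands. The summand $(r,a)$ lies in perverse degree $n'-r+2a$, which exceeds $m$ unless $(r,a)=(f,0)$. The sheaf $\Q_{\Omega'}$ lies in perverse degrees at most $m$, so $\Q_{\Omega'}\to Rg_*\Q_{X'}$ factors through the summand $(f,0)$. Since $[P]$ is pulled back from $H^{2m}_0(\Omega')$, it belongs to this summand.

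Next, $2c$ is the lowest degree of $H^*_0(X')$. So $\alpha$ has components only in summands $(r,0)$. These satisfy $n'-r\leq 2c$, because the costalk of a perverse sheaf lies in nonnegative degrees. Hence $r\geq k-c\geq k-f$, by \eqref{numbers}. It follows that $h^{k-f}\alpha$ belongs to the summands $(r,k-f)$. As $k-f\geq 1$, this is a contradiction.
\end{proof}

\section{Extremality and existence of the geometric quotient}

\begin{proof}[Proof of Theorem \ref{base}]
Propositions \ref{local} and \ref{ineq} give $\dim G\leq t\leq n-2d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{base}, every irreducible curve in $B$ lies in a class, and $B=\emptyset$ if $n<2d$. We conclude along the lines of \cite[Proposition 2]{BCD}. By Lemma \ref{divisor}, the divisor $D$ is nef, and an irreducible curve has degree zero for $D$ if and only if it lies in a class.

Let $M$ be any divisor on $X$ with $M\cdot[V]>0$. Then $e^*M$ is $p$-ample, so $e^*M+Np^*\lambda$ is ample for large $N$. Since
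$$e^*(M+ND)=(e^*M+Np^*\lambda)+NE_Z,$$
the divisor $M+ND$ is positive on the curves not contained in $B$. It is also positive on the curves in $B$, which are proportional to $[V]$. So it is nef, and every $\gamma\in\NEb(X)\cap D^\perp$ satisfies $M\cdot\gamma\geq 0$. As this holds for all such $M$, we get $\gamma\in\R_{\geq 0}[V]$. Thus $\R_{\geq 0}[V]=\NEb(X)\cap D^\perp$ is an extremal ray.

This ray is $K_X$-negative, so it can be contracted. The contraction has connected fibers, and the irreducible curves it contracts are those lying in a class. Its fibers are therefore the classes. If $B=\emptyset$, they all have dimension $f$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{fano}]
We argue as in \cite[Proposition 4.1]{NO2}, with Theorem \ref{base} in place of the dimension count made there. In case $(ii)$ set $\iota:=d$. By the cone theorem, $[V]$ is a positive combination of generators of $K_X$-negative extremal rays of length at least $\iota$. In case $(ii)$ these are rays of the face $\NEb(X)\cap(K_X+dH)^\perp$.

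Suppose that $[V]$ is not extremal. Since $D\cdot[V]=0$, one of these rays $R$ has $D\cdot R\leq 0$. No curve of $R$ lies in a class, so the locus of $R$ is contained in $B$ by Lemma \ref{divisor}. Let $G$ be a component of a nontrivial fiber of the contraction of $R$. The Ionescu--Wi\'sniewski inequality \cite[Theorem 1.1]{wisniewski} gives $\dim B+\dim G\geq n+\iota-1$, hence $\dim G\geq\iota+1$. Theorem \ref{base} then gives $n\geq 2d+\iota+1$, a contradiction.
\end{proof}

\section{The boundary cases: proof of Theorem \ref{sharp}}

\noindent Part $(i)$ is well known; for $d=2$ it is \cite[Example 2]{BCD}. The divisor $\sum_{i=0}^dx_iy_i=0$ in $\p^{d+1}_y\times\p^d_x$ is smooth of dimension $2d$. Its fibers over $\p^{d+1}$ are spaces $\p^{d-1}$, except for one $\p^d$. The lines in the fibers form the required family.

For $(ii)$ we make the fibers jump along a curve, as for the B\u{a}nic\u{a} sheaves of \cite{BW}. We then flip other curves in the base, so that the base is no longer projective while the total space still is. Set $m:=d+2\geq 4$.

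\step{Step 1: a fibration which jumps along a rational normal curve.}
For $y\in\p^m$ consider the matrix
$$M(y)=\begin{pmatrix}y_0&y_1&\cdots&y_{m-1}\\ y_1&y_2&\cdots&y_m\end{pmatrix}.$$
Its maximal minors generate the ideal of a rational normal curve $C\subset\p^m$. Let
$$X_0:=\{(y,x)\in\p^m\times\p^{m-1}\mid M(y)x=0\}.$$
For each $x$ the two equations in $y$ are independent. So $X_0$ is a $\p^{m-2}$-bundle over $\p^{m-1}$, of dimension $2d+1$. Near a point of $C$, row and column operations reduce its equations to $\sum_{i=0}^dw_ix_i=0$ in a $\p^d$-bundle, where $w_0,\dotsc,w_d$ are local equations of $C$.

Choose distinct points $P_1,\dotsc,P_{2m}$ on $C$. Let $Y_1\to\p^m$ be their blow-up, with exceptional divisors $E_1,\dotsc,E_{2m}$. Let $C_1\subset Y_1$ and $X_1\subset Y_1\times\p^{m-1}$ be the strict transforms of $C$ and $X_0$. Then $X_1$ is the blow-up of $X_0$ along the smooth fibers over the $P_i$, so it is smooth. Its Picard group is generated by the pull-backs of the $E_i$ and of the hyperplane classes $A$ of $\p^m$ and $H$ of $\p^{m-1}$.

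The local equation shows that the fibers of $X_1\to Y_1$ are linear subspaces of $\p^{m-1}$, of dimension $d$ over $C_1$ and $d-1$ elsewhere. They define a morphism $\kappa$ from $Y_1\setminus C_1$ to a Grassmannian, given by the minors of $M$.

For $i\neq j$, let $\ell_{ij}\subset Y_1$ be the strict transform of the line through $P_i$ and $P_j$. These curves are pairwise disjoint, they miss $C_1$, and they have normal bundle $\ol(-1)^{\oplus(d+1)}$. The map $\kappa$ is constant on $\ell_{ij}$, since there the row space of $M$ is spanned by the rows of $M(P_i)$ and $M(P_j)$. So the preimage of $\ell_{ij}$ in $X_1$ is a product $\ell_{ij}\times\p^{d-1}$.

\step{Step 2: a contraction of $X_1$.}
The points $P_i$ are cut out, as a scheme, by the minors of $M$ and one more quadric. So $Q:=2A-\sum E_i$ is base point free, and defines a morphism $\psi\colon Y_1\to\p^N$. We claim that the curves contracted by $\psi$ are exactly $C_1$ and the $\ell_{ij}$. (For $m=3$ these are the sixteen classical curves on the Weddle surface.)

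They all have degree zero for $Q$. Conversely, take a contracted curve other than $C_1$. It does not lie in any $E_i$, where $Q$ is ample. The map $\kappa$ is constant on it, so its image in $\p^m$ lies in the linear space $\Lambda$ of points $y$ such that the rows of $M(y)$ belong to a fixed two-dimensional space. On $\Lambda$, the matrix $M$ reduces to a $2\times2$ matrix, whose determinant vanishes only at points of $C$. As $C$ is not a plane curve, $\Lambda$ is a line. Having degree zero for $Q$, it passes through two of the $P_i$.

No $x\in\p^{m-1}$ satisfies $M(y)x=0$ for all $y\in C$. Hence the only curves of $X_1$ contracted by $\psi\times\mathrm{id}\colon X_1\to\p^N\times\p^{m-1}$ are those of the form $\ell_{ij}\times\{x\}$.

\step{Step 3: the variety $X$ and the family $V$.}
Blow up all the $\ell_{ij}$ in $Y_1$. The exceptional divisors are copies of $\p^1\times\p^d$ with normal bundle $\ol(-1,-1)$. By \cite{FN} they can be contracted onto their second factors $\Pi_{ij}\cong\p^d$, which gives a Moishezon manifold $Y_2$. The maps $\kappa$ and $\psi$ are constant on each $\ell_{ij}$, so they descend to $Y_2\setminus C_1$ and to $Y_2$.

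Let $X\subset Y_2\times\p^{m-1}$ be the strict transform of $X_1$. Over a neighborhood of $\Pi_{ij}$ it is the $\p^{d-1}$-bundle defined by $\kappa$, and elsewhere it coincides with $X_1$. So $X$ is smooth of dimension $2d+1$, and isomorphic to $X_1$ in codimension one. We keep the names $A$, $H$, $E_i$ for the generators of $\Pic X$.

Let $\ell'_{ij}$ be a line in $\Pi_{ij}\times\{x\}\subset X$. The flip reverses intersection numbers, so
$$H\cdot\ell'_{ij}=0,\qquad A\cdot\ell'_{ij}=E_i\cdot\ell'_{ij}=E_j\cdot\ell'_{ij}=-1,$$
and the other exceptional divisors have degree zero on $\ell'_{ij}$. By Step 2, the positive-dimensional components of the fibers of $X\to\p^N\times\p^{m-1}$ are the $\Pi_{ij}\times\{x\}$. Thus $-A$ is relatively ample for this morphism, and $X$ is projective.

Let $V$ be the family of deformations of a line in a general fiber $\p^{d-1}$ of $X\to Y_2$. It is covering, of degree $d$. Every cycle in its closure lies in a fiber and has degree one for $H$, so it is a line. Hence $V$ is unsplit.

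\step{Step 4: $[V]$ is not extremal.}
Consider the curve in $X_0$ given by
$$y=(1:s:\cdots:s^m),\qquad x=(s:-1:0:\cdots:0),$$
and let $\sigma\subset X$ be its strict transform. It is a section over $C_1$, so it misses the flipped locus. We have $H\cdot\sigma=1$, $A\cdot\sigma=m$ and $E_i\cdot\sigma=1$ for all $i$. Comparing degrees on the generators of $\Pic X$, we find
$$[V]=[\sigma]+[\ell'_{1,2}]+[\ell'_{3,4}]+\cdots+[\ell'_{2m-1,2m}].$$
Since $[\sigma]$ is not proportional to $[V]$, the ray $\R_{\geq 0}[V]$ is not extremal.\qed

\begin{remark}
The results of \cite{BCD} allow quasi-unsplit families and $\Q$-factorial singularities, but Theorem \ref{main} as stated extends to neither. Let $d\geq 3$. On the variety $X$ just constructed, the conics in the general fibers over $Y_2$ and their limits form a quasi-unsplit family of degree $2d$ whose ray is not extremal. The hypersurface $x_0y_0+x_1y_1+x_2y_2=0$ in $\p^3_y\times\p^d_x$ is normal and locally factorial, of dimension $d+2<2d$. The lines in its fibers over $\p^3$ have degree $d$, and the dimension of these fibers is not constant.
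\end{remark}

\end{document}
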